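\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\def\Cay{\mathrm{Cay}}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\Si{\Sigma}

\begin{document}

\title{Hamilton decompositions of Cayley graphs on abelian groups with no small prime divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Alspach's conjecture on Hamilton decompositions, in every valency, for all finite abelian groups whose order has no prime divisor below an absolute constant. We also prove it for Cayley graphs of valency $d$ on arbitrary abelian groups of odd order in which every generator has order at least $10^3\max\{d,10\}$.
\end{abstract}

\section{Introduction}
\label{sec:int}

Throughout, graphs are finite and simple, and abelian groups are finite and written additively. A \emph{$2$-factor} of a graph is a spanning subgraph whose components are cycles, and a \emph{Hamilton cycle} is a connected $2$-factor. A \emph{Hamilton decomposition} is a partition of the edge set into Hamilton cycles. Let $\Ga$ be an abelian group and $S$ a subset of $\Ga\setminus\{0\}$ with $S=-S$. The \emph{Cayley graph} $\Cay(\Ga,S)$ has vertex set $\Ga$, with $x$ adjacent to $y$ when $y-x\in S$. It has valency $|S|$, and it is connected exactly when $S$ generates $\Ga$.

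A problem posed by Alspach \cite{A1984} in 1984 is now known as Alspach's conjecture: Every connected Cayley graph of even valency on an abelian group has a Hamilton decomposition. Bermond, Favaron and Mah\'eo \cite{BFM1989} proved it for valency $4$. For valency $6$ it was proved for groups of odd order \cite{WLK2009} and in several cases of even order \cite{D2006,W2012}. Liu proved it when $S$ comes from a minimal generating set of a group of odd order \cite{L1996}, and under a stronger minimality assumption for groups of even order \cite{L2003}. It also holds for Paley graphs \cite{ABD2012}, for groups of order $p^2$ or $pq$ with $p,q$ prime \cite{ABK2014,LWS2000}, and for large dense graphs that are robust expanders \cite{KO2014}. Erde, Lehner and Pitz \cite{ELP2020} obtained an analogue for one-ended infinite abelian groups with generators of infinite order. The statement fails for vertex-transitive graphs in general \cite{BD2015}, and the existence of even one Hamilton cycle in connected vertex-transitive graphs of prime-power order at least three was established only recently \cite{MMM2026}. See \cite{ABS1990} for the earlier history.

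Our main result places no restriction on the valency, on the set $S$, or on the rank or number of prime factors of the group.

\begin{theorem}
\label{main}
There is an absolute constant $p_0$ with the following property. If $\Ga$ is an abelian group whose order has no prime divisor less than $p_0$, then every connected Cayley graph on $\Ga$ has a Hamilton decomposition.
\end{theorem}

Thus the conjecture holds for all abelian $p$-groups, for all but finitely many primes $p$. It also holds for all abelian groups of order $n$ for a set of integers $n$ of positive density, whereas the orders $p$, $p^2$ and $pq$ have density zero. Small odd primes can be allowed as long as $S$ is not concentrated in a small subgroup.

\begin{theorem}
\label{sparse}
Let $\Cay(\Ga,S)$ be a connected Cayley graph on an abelian group of odd order. Suppose that every element of $S$ has order at least $10^4$, and that every proper subgroup containing more than two thirds of $S$ has order at least $10^3|S|$. Then $\Cay(\Ga,S)$ has a Hamilton decomposition.
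\end{theorem}

Both hypotheses hold if every element of $S$ has order at least $10^3\max\{|S|,10\}$. Our proof of Theorem \ref{main} gives $p_0=10^{30}$, and no constant has been optimized. We do not settle the whole conjecture: groups of even order and generators of small order are not covered.

The proof bears some resemblance to the work of Zhang and Zhou \cite{ZZ2022} on nowhere-zero $3$-flows in nilpotently vertex-transitive graphs, which builds on \cite{NS2009}. They split the graph into spanning subgraphs generated by single group elements and argue by induction over central quotients. Where the induction stops, they use the ladders that a central element forms with invariant $2$-factors. One ladder may be obstructed by parity, but two overlapping ladders are not. Our proof has a similar splitting, and uses two ladders that share a rail instead of their rungs. Such a pair lets us merge three cycles of one $2$-factor without breaking any cycle of another, and so the cycles of each $2$-factor can be made to grow along a chain of subgroups. Switching colours on $4$-cycles is the standard tool for Alspach's conjecture \cite{BFM1989,ELP2020,L1996}, and related switching patterns were used for Cartesian products in \cite{AS1982,S1991}.

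Section \ref{sec:pre} fixes the notation and records how a cycle changes under switching. Section \ref{sec:join} introduces double ladders and the merging operation. Section \ref{sec:tech} contains the technical lemmas, most of which deal with a small subgroup containing most of $S$. The two theorems are proved in Section \ref{sec:pf}.

\section{Preparations}
\label{sec:pre}

From now on $\Ga$ is a nontrivial abelian group of odd order and $G=\Cay(\Ga,S)$ is connected. Write $S=T\cup(-T)$, where $|T|=k=|S|/2$. Every edge of $G$ can be written uniquely as $\{x,x+s\}$ with $x\in\Ga$ and $s\in T$. We call it the \emph{$s$-edge at $x$}, and we call $s$ its \emph{type}. A \emph{colouring} is a map $E(G)\to T$ in which every colour class is a $2$-factor. An edge is \emph{standard} if its colour equals its type. We start with the colouring in which all edges are standard, and seek one in which all colour classes are connected.

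We need the following theorem of Haxell.

\begin{lem}
{\rm\cite{H2001}}
\label{haxell}
Suppose that the vertex set of a graph of maximum valency at most $\Delta$ is partitioned into nonempty classes of size at least $2\Delta$. Then some independent set contains a vertex from every class.
\end{lem}

Let $F$ be a disjoint union of cycles in $G$. Consider a $4$-cycle of $G$ in which two opposite edges $e,f$ belong to $F$ and the other two do not. Replacing $e$ and $f$ in $F$ by the other two edges is called an \emph{exchange at $\{e,f\}$}. If the edges of a $4$-cycle alternate between two colours, then \emph{switching} it means interchanging these colours on it. This performs an exchange in each of the two colour classes and gives another colouring.

If $e$ and $f$ lie in different cycles of $F$, then the exchange merges these cycles into one. Suppose instead that they lie in one cycle $C$, and orient $C$. If the new edges join tail to tail and head to head, then the exchange is \emph{reversing}. It yields a single cycle, in which one of the two paths of $C-\{e,f\}$ is traversed backwards. Otherwise the exchange is \emph{splitting}, and it closes each of these paths into a cycle. Exchanges at disjoint pairs $\{e,f\}$ and $\{e',f'\}$ of edges of $C$ \emph{cross} if $e'$ and $f'$ lie in different paths of $C-\{e,f\}$. The next observation is folklore.

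\begin{lem}
\label{two}
Consider two exchanges on a cycle $C$ whose $4$-cycles are edge-disjoint. Performing both yields a single cycle on $V(C)$ if either
\begin{itemize}
\item[\rm(a)] they cross and at least one of them is splitting; or
\item[\rm(b)] they do not cross and both are reversing.
\end{itemize}
\end{lem}

\begin{proof}
If both are splitting and they cross, then the second merges the two cycles created by the first. In the remaining cases perform a reversing exchange first. The other exchange changes its kind if and only if exactly one of its edges lies in the reversed path, that is, if and only if the two cross. So it is now reversing.
\end{proof}

\begin{lem}
\label{many}
Let $R$ be a matching contained in a cycle $C$. Among any family of more than $3|R|$ exchanges at distinct pairs of edges of $R$, there are two with vertex-disjoint $4$-cycles which together turn $C$ into a single cycle.
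\end{lem}

\begin{proof}
Represent the edges of $R$ by points on a circle, in their order along $C$, and the exchanges by chords. An outerplanar graph on $|R|$ vertices has at most $2|R|$ edges. So if more than $2|R|$ exchanges are splitting, then two of them cross, and Lemma \ref{two}(a) applies.

Otherwise more than $|R|$ are reversing, and we apply a well-known argument of Perles to their chords. At each point mark the chord, if any, that leads to its first neighbour in clockwise order. Some chord $ef$ is unmarked. The chords marked at $e$ and at $f$ lie on opposite sides of $ef$, so they are disjoint and do not cross. Now Lemma \ref{two}(b) applies.
\end{proof}

\section{Double ladders and joins}
\label{sec:join}

\subsection{Double ladders}

Let $u,s\in T$ be distinct and let $P$ be a path $x,x+u,\ldots,x+\ell u$. Consider the paths $P-s$, $P$, $P+s$, called \emph{rails}, and the edges $\{y,y\pm s\}$ with $y\in V(P)$, called \emph{rungs}. If all the edges so listed are distinct, then they form a \emph{double ladder}. It has two \emph{sides}, namely the ladders between $P$ and $P-s$ and between $P$ and $P+s$. The squares of each side are numbered $1,\ldots,\ell$ along $P$.

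\begin{lem}
\label{ladder}
Suppose that a cycle $C$ contains the three rails of a double ladder and none of its rungs. Then the sides can be named first and second so that, whenever $i<j$, the exchanges on square $i$ of the first side and square $j$ of the second side together turn $C$ into a single cycle. The naming depends only on the cyclic order and the directions in which $C$ traverses the rails.
\end{lem}

\begin{proof}
The exchange on a square is reversing exactly when $C$ traverses the two rails concerned in the same direction. So its kind depends only on its side. Take one square from each side, with different numbers. The rails are edge-disjoint segments of $C$. Hence the cyclic order of the four edges to be removed is determined by the order of the two that lie on the middle rail, and these two are consecutive among the four. It follows that the exchanges cross for one of the two orders and do not cross for the other. By Lemma \ref{two}, one of the orders yields a single cycle.
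\end{proof}

Let $s,b\in T$ with $b\notin\langle s\rangle$. Since $|\Ga|$ is odd, the nine vertices $x+is+jb$ with $i,j\in\{-1,0,1\}$ are distinct. The $3\times3$ grid on them is called the \emph{$\{s,b\}$-patch with centre $x$}. Its twelve edges form three \emph{$s$-rails} and three \emph{$b$-rails}, and it is a double ladder in both directions.

\begin{coro}
\label{patch}
Suppose that all edges of a patch are standard. Suppose that the rails of one colour lie in three different cycles of that colour, and that the rails of the other colour lie either in one cycle or in three different cycles. Then the patch can be recoloured so that, in each of the two colours, the cycles through the rails are replaced by one cycle on the union of their vertex sets.
\end{coro}

\begin{proof}
Switch one of the two diagonal pairs of squares. In a colour whose rails lie in three different cycles, either pair merges these cycles. If the rails of the other colour lie in one cycle, then choose the pair given by Lemma \ref{ladder}.
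\end{proof}

\subsection{Joins}

A \emph{state} is a family $(\La_s)_{s\in T}$ of subgroups of $\Ga$ with $s\in\La_s$. A colouring \emph{realizes} it if, for every $s$, the vertex sets of the cycles of colour $s$ are the cosets of $\La_s$. The standard colouring realizes the \emph{initial} state $\La_s=\langle s\rangle$. A colouring that realizes the \emph{final} state $\La_s=\Ga$ is a Hamilton decomposition.

Let $s,b\in T$ with $b\notin\La_s$. The \emph{join} of $s$ with $b$ replaces $\La_s$ by $\langle\La_s,b\rangle$ and $\La_b$ by $\langle\La_b,s\rangle$. So $\La_s$ grows, while $\La_b$ grows only if $s\notin\La_b$. We now describe where patches are needed to carry out a join.

Let $\La\le\Ga$ and $b\notin\La$. Then $h=|\langle\La,b\rangle:\La|$ is odd. Fix a representative $y$ of each coset of $\langle\La,b\rangle$, and call the cosets
\[
K=y+jb+\La,\qquad j=1,3,\ldots,h-2,
\]
the \emph{middle cosets} for $(\La,b)$. They cover a proportion $(h-1)/(2h)\ge1/3$ of every coset of $\langle b\rangle$. Within a coset of $\langle\La,b\rangle$ the \emph{triples} $\{K-b,K,K+b\}$ form a chain in which consecutive triples share one member. Suppose that we merge the triples one at a time, in any order. Then the members of a triple not yet merged always lie in three different classes, and the final classes are the cosets of $\langle\La,b\rangle$.

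The \emph{tasks} of the join of $s$ with $b$ are the following subsets of $\Ga$.
\begin{itemize}
\item If $s\in\La_b$, then they are the middle cosets for $(\La_s,b)$. We say that these tasks belong to $\La_s$.
\item If $s\notin\La_b$, then the tasks belonging to $\La_b$ are the middle cosets for $(\La_b,s)$. Let $Z$ be their union. The tasks belonging to $\La_s$ are the sets $K\cap Z$, where $K$ is a middle coset for $(\La_s,b)$.
\end{itemize}
In the second case $K$ is a union of cosets of $\langle s\rangle$, so $|K\cap Z|\ge|K|/3$. Thus, in all cases, the tasks belonging to a growing subgroup $\La$ are pairwise disjoint and have size at least $|\La|/3$.

\begin{lem}
\label{join}
Suppose that a colouring realizes a state with $b\notin\La_s$. For each task of the join of $s$ with $b$, let an $\{s,b\}$-patch with centre in that task be given. If these patches are edge-disjoint and all their edges are standard, then they can be recoloured so as to realize the state after the join.
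\end{lem}

\begin{proof}
First apply Corollary \ref{patch} in turn to the patches of the tasks belonging to $\La_s$. Each time, the $s$-rails lie in the members of a triple for $(\La_s,b)$ that has not yet been merged, and so in three different cycles. If $s\in\La_b$, then the $b$-rails lie in one cycle. Otherwise they lie in the members of a triple for $(\La_b,s)$, and so in one cycle or in three. Hence the corollary applies, and its only effect on the vertex sets of the cycles is to merge triples. Afterwards the cycles of colour $s$ span the cosets of $\langle\La_s,b\rangle$.

If $s\notin\La_b$, then go through the triples for $(\La_b,s)$ that have not been merged. In the patch of the corresponding task, the $b$-rails lie in three different cycles and the $s$-rails now lie in one. So Corollary \ref{patch} merges these triples as well.
\end{proof}

The \emph{weight} of a join is the sum of $1/|\La|$ over the one or two subgroups $\La$ that grow, their orders being taken before the join. Given a collection of joins, each applied to a specified state, the \emph{cost} of $c\in T$ is the total weight of the joins in which $c$ takes part.

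\begin{lem}
\label{select}
Suppose that $E(G)$ is partitioned into bundles, each consisting of at most $M$ edges of one type. Consider a collection of joins in which every element of $T$ has cost at most $1/(432M)$. Then for every task of every join one can choose a patch with centre in that task so that no bundle meets two of the chosen patches.
\end{lem}

\begin{proof}
Let $N$ be a common multiple of the sizes of all tasks. For each task form a class of $N$ candidates by listing each of its possible patches equally often. Declare candidates in different classes adjacent if they meet a common bundle.

Let $e$ be an edge of type $c$, and let $\La$ be a subgroup that grows in a join involving $c$. Exactly six centres give a patch for this join that contains $e$. Each lies in at most one task belonging to $\La$, where it is listed at most $3N/|\La|$ times. Summing over all such joins and subgroups, we see that $e$ lies in at most $18N/(432M)$ candidates. The bundles meeting a given patch contain at most $12M$ edges. So every candidate has at most $N/2$ neighbours, and Lemma \ref{haxell} applies.
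\end{proof}

\section{Technical Lemmas}
\label{sec:tech}

Call a subgroup \emph{heavy} if it contains more than $2k/3$ elements of $T$. A small heavy subgroup $\Si$ is an obstacle, since the edges leaving it may be too few for Lemma \ref{select}. To pass it we allow one more operation on states. Let $b\in T\setminus\Si$, and let $W\subseteq T$ have even size. Suppose that
\[
\La_b=\Ga,\qquad \La_s=\Si\ \mbox{ for all } s\in W,\qquad \La_s\ge\Si\ \mbox{ for all } s\in T.
\]
The \emph{jump} $(\Si,b,W)$ replaces $\La_s$ by $\langle\Si,b\rangle$ for every $s\in W$.

\begin{lem}
\label{schedule}
Let $\omega$ be the least order of an element of $T$, and let $\Si\le\Ga$ have order $q$. Suppose that every heavy subgroup other than $\Si$ and $\Ga$ has order at least $m$. Then the final state can be reached from the initial state by joins and, if $\Si\ne\Ga$, one jump $(\Si,b,W)$, in such a way that the joins give every element of $T$ cost at most
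\[
\frac{9}{\omega}+\frac{3k}{2m}+\varepsilon .
\]
Here $\varepsilon=0$ if $\Si=\Ga$, and $\varepsilon=(1+\log_3q)/q$ otherwise.
\end{lem}

\begin{proof}
We use the following rule. Among the $s\in T$ with $\La_s\notin\{\Si,\Ga\}$, choose one with $|\La_s|$ minimum, called the \emph{leader}. Join it with some element of $T\setminus\La_s$, called the \emph{helper}. Every element of $T$ carries a \emph{load}, initially zero. If $\La_s$ is not heavy, then choose a helper of minimum load and increase its load by $1/|\La_s|$. If $\La_s$ is heavy, then choose any helper.

Apply the rule for as long as possible. If $\Si=\Ga$, then we reach the final state. Otherwise we reach a state in which every $\La_s$ is $\Si$ or $\Ga$. Take $b\in T\setminus\Si$, so that $\La_b=\Ga$. If the number of $s$ with $\La_s=\Si$ is odd, then join one of them with $b$. This extra join has weight $1/q$. Let $W$ consist of the remaining such $s$ and make the jump $(\Si,b,W)$. All subgroups now properly contain $\Si$, so further use of the rule leads to the final state.

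Fix $c\in T$. Each time $\La_c$ grows, its order is at least tripled. So the terms $1/|\La_c|$ contribute at most $3/(2\omega)$ to the cost of $c$. It remains to bound the terms coming from the partners of $c$ under the rule.

Suppose that $c$ is the leader and the subgroup $\La$ of its helper grows. Then either $|\La|\ge|\La_c|$ or $\La=\Si$. The terms of the former kind add up to at most $3/(2\omega)$. In the latter case the helper lies in $\Si\setminus\La_c$, so $\La_c\cap\Si$ grows. This happens at most $\log_3q$ times and contributes at most $(\log_3q)/q$.

Suppose that $c$ is the helper. The leaders with heavy subgroups contribute at most $3k/(2m)$ altogether, by summing a geometric series for each leader. The others contribute the final load of $c$. The sum of all loads never exceeds $3k/(2\omega)$, and whenever the load of $c$ is increased, it is the least among at least $k/3$ loads. So the final load of $c$ is at most $9/(2\omega)+1/\omega$. Adding these bounds and the weight of the extra join proves the lemma.
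\end{proof}

The rest of this section shows how to carry out a jump. For $u,s\in T$ and $x\in\Ga$, suppose that the vertices $x+iu+js$ with $-4\le i,j\le5$ are distinct. Then $R(x;u,s)$ denotes the $10\times10$ grid on them, which has $90$ edges of each of the types $u$ and $s$. The next lemma changes the colour of a prescribed edge.

\begin{lem}
\label{recolour}
Suppose that all edges of $R(x;u,s)$ are standard, and that its vertices lie in one cycle of colour $u$ and in one cycle of colour $s$. Then $R(x;u,s)$ can be recoloured so that $\{x,x+u\}$ receives colour $s$ and, in every colour, the vertex sets of the cycles are unchanged.
\end{lem}

\begin{proof}
We call the paths of type $u$ in the grid rows, indexed by $j$, and those of type $s$ columns, indexed by $i$. Let $Q(i,j)$ be the square between columns $i,i+1$ and rows $j,j+1$. We shall switch
\[
Q(0,0),\quad Q(\alpha,1),\quad Q(1,\beta),\quad Q(\alpha',\beta'),
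\]
where each of $\{\alpha,\alpha'\}$ and $\{\beta,\beta'\}$ is either $\{3,4\}$ or $\{-4,-3\}$. These squares are edge-disjoint, and switching $Q(0,0)$ gives $\{x,x+u\}$ colour $s$.

The squares $Q(0,0)$ and $Q(\alpha,1)$ lie on different sides of the double ladder whose rails are rows $0,1,2$. By Lemma \ref{ladder}, we can choose the sign of $\alpha$ so that their exchanges turn the cycle of colour $u$ into a single cycle $C_u$. The way in which they connect the six ends of these rows depends only on this sign. Hence so do the cyclic order and the directions of the other rows in $C_u$. In the same way, choose the sign of $\beta$ so that the exchanges on $Q(0,0)$ and $Q(1,\beta)$ turn the cycle of colour $s$ into a single cycle $C_s$. The sets $\{\alpha,\alpha'\}$ and $\{\beta,\beta'\}$ are now fixed.

The squares $Q(1,\beta)$ and $Q(\alpha',\beta')$ lie on different sides of the double ladder whose rails are rows $3,4,5$ or rows $-4,-3,-2$. Their order along it is fixed by the sign of $\alpha'$, and interchanging $\beta$ and $\beta'$ interchanges their sides. By Lemma \ref{ladder}, we can choose $\beta$ so that their exchanges turn $C_u$ into a single cycle, for both remaining values of $\alpha$. Symmetrically, we can choose $\alpha$ so that the exchanges on $Q(\alpha,1)$ and $Q(\alpha',\beta')$ turn $C_s$ into a single cycle.
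\end{proof}

Set
\[
p_0=10^{30},\qquad \gamma=10^{-10},\qquad \eta=10^{-14}.
\]
In the next two lemmas we assume that $|\Ga|$ has no prime divisor less than $p_0$, and that $\Si$ is a proper subgroup of order $q$ with
\[
t:=|T\cap\Si|\ge q/3000 .
\]
Then $q\ge p_0$ and $t<q/2$. The cosets of $\Si$ are called \emph{layers}. Each of them induces a copy of $\Cay(\Si,S\cap\Si)$, which has valency $2t$.

\begin{lem}
\label{edges}
If $t\le0.49q$, then every subset $U$ of a layer with $|U|\ge q-2t-\gamma q$ spans at least $\gamma q^2$ edges.
\end{lem}

\begin{proof}
We may assume that $U\subseteq\Si$. Suppose that $U$ spans fewer than $\gamma q^2$ edges. Since $|U|\ge q/100$, the set $U'$ of vertices of $U$ with at most $400\gamma q$ neighbours in $U$ has size at least $q/200$. Put $N=\Si\setminus S$, so that $|N|=q-2t\le|U|+\gamma q$. For $x\in U'$ we have $|U\setminus(x+N)|\le400\gamma q$, and hence $|U\mathbin{\triangle}(x+N)|\le801\gamma q$. So the function
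\[
f(y)=|N\mathbin{\triangle}(y+N)|
\]
is at most $1602\gamma q$ on $U'-U'$. It also satisfies $f(y+z)\le f(y)+f(z)$.

The set $U'-U'$ generates a subgroup of index at most $200$ in $\Si$, which must be $\Si$ itself. In the connected Cayley graph defined by its nonzero elements, every closed neighbourhood has size at least $q/200$. The closed neighbourhoods of every third vertex on a shortest path are disjoint, so the diameter is less than $600$. Therefore $f(y)\le10^6\gamma q=10^{-4}q$ for all $y\in\Si$. But the average of $f$ over $\Si$ is $4t(q-2t)/q\ge10^{-3}q$, a contradiction.
\end{proof}

\begin{lem}
\label{jump}
Suppose that a colouring realizes a state to which the jump $(\Si,b,W)$ applies. Let $F$ be a set of edges containing all non-standard edges. Suppose that, for every layer $L$ and every $c\in T$, at most $\eta q$ of the $c$-edges at vertices of $L$ belong to $F$. Then the state after the jump can be realized by recolouring edges outside $F$.
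\end{lem}

\begin{proof}
We treat the cosets of $\langle\Si,b\rangle$ one at a time. Let $L_0,\ldots,L_{h-1}$ be the layers in such a coset, where $h\ge3$ is odd, $L_{g+1}=L_g+b$ and $L_h=L_0$. For each $s\in W$ we must merge the $h$ cycles of colour $s$ on these layers. After every operation below, colour $b$ will again be a Hamilton cycle of $G$, and the only vertex sets of cycles that change will be those being merged. In particular, every layer always lies within one cycle of each colour.

An edge is \emph{used} if it lies in $F$, or lies in a grid to which we have applied Lemma \ref{recolour}, or has otherwise been recoloured. Unused edges are standard, and each operation will involve only edges that are unused when it begins. A type $u\in T\cap\Si$ is \emph{crowded} in a layer if that layer contains at least $2\eta q$ used $u$-edges. For $s\in W$, a $u$-edge $\{x,x+u\}$ in a layer is \emph{$s$-free} if $u$ is not crowded there, and $R(x;u,s)$ is defined and has no used edge. By Lemma \ref{recolour}, an $s$-free edge can be given colour $s$.

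For each $s\in W$ we shall do this at most twice in each layer, and each operation will use at most two grids in a layer. Thus at most $360t$ edges outside $F$ become used in a layer, and at most $360t/(\eta q)\le180/\eta$ types are crowded there. Moreover, a layer never contains more than $2\eta q+360\le3\eta q$ used edges of any one type. The grid $R(x;u,s)$ is defined unless $iu=js$ for some $i,j$ with $1\le i\le9$ and $1\le|j|\le9$, which excludes at most $162$ types $u$. For each other $u$, a given edge of type $u$ or $s$ lies in $90$ of the grids $R(x;u,s)$. So, at all times, the number of edges in a layer that are not $s$-free is at most
\begin{equation}
\label{free}
(162+180/\eta)q+180\cdot3\eta q\cdot t\le300\eta q^2 .
\end{equation}

Put $r=0$ if $t\le0.49q$, and $r=\min\{|W|,2\lfloor q/20\rfloor\}$ otherwise. We handle $r$ of the colours in $W$ in Step 1, which spends one $b$-edge per colour between consecutive layers. The others are handled in Step 2, which spends at most two.

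\smallskip
\textsf{Step 1.} The first $r$ colours.
\smallskip

Here $t>0.49q$. Let $s$ be the next colour to be handled. Call a vertex \emph{good} if at most $0.01q$ of its edges within its layer fail to be $s$-free. By \eqref{free}, all but at most $0.01q$ vertices of each layer are good. A good vertex is joined by $s$-free edges to all but at most $0.03q$ vertices of its layer. At most $\eta q+r\le0.11q$ of the $b$-edges between two consecutive layers are used.

Choose $x_0\in L_0$ such that $x_0$ and $x_0+b$ are good and the edge between them is unused. Deleting this edge from the cycle of colour $b$ leaves a Hamilton path from $x_0+b$ to $x_0$. We move the first end of this path through the layers, two at a time, in the manner of P\'osa's rotations \cite{P1976}.

Suppose that $g\in\{1,3,\ldots,h-2\}$ and that the current Hamilton path $P$ runs from a good vertex $v\in L_g$ to $x_0$. Consider the vertices $y\in L_g$ for which
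\begin{itemize}
\item $\{v,y\}$ is an $s$-free edge, and the $b$-edges at $y$ and $y+b$ are unused;
\item $y+b$ and $y+2b$ are good;
\item if $g=h-2$, then $\{y+2b,x_0\}$ is an $s$-free edge.
\end{itemize}
There are at least $(1-0.03-0.22-0.02-0.03)q>q/2$ of them. For each of them, $y,y+b,y+2b$ is a subpath of $P$, and at least $q/4$ of these subpaths are traversed in the same direction. Among the corresponding vertices we can therefore find $y$ and $z$ such that $\{y+b,z+b\}$ is an $s$-free edge. After interchanging $y$ and $z$ if necessary, $P$ has one of the forms
\begin{align*}
&v,\ldots,y+b,\ y,\ldots,z+2b,\ z+b,\ldots,x_0,\\
&v,\ldots,z+b,\ z+2b,\ldots,y,\ y+b,\ldots,x_0 .
\end{align*}
Delete $\{y,y+b\}$ and $\{z+b,z+2b\}$, and insert $\{v,y\}$ and $\{y+b,z+b\}$. In both cases the result is a Hamilton path from the good vertex $z+2b\in L_{g+2}$ to $x_0$. After the move with $g=h-2$, insert $\{z+2b,x_0\}$ to obtain a Hamilton cycle.

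We have inserted exactly one $s$-free edge in each layer, and the inserted and deleted edges alternate along a cycle $D$ of length $2h$. Give the inserted edges colour $s$ by Lemma \ref{recolour}, and then interchange the colours $s$ and $b$ on $D$. Colour $b$ becomes the Hamilton cycle just constructed. Colour $s$ now consists of a spanning path in each of the $h$ layers, and the $b$-edges of $D$ link these paths into one cycle.

\smallskip
\textsf{Step 2.} The remaining colours.
\smallskip

Since $|W|-r$ is even, we can split these colours into pairs. For each pair $\{s,s'\}$ and for $g=0,\ldots,h-2$ in turn, we merge the cycle on $L_0\cup\cdots\cup L_g$ with the cycle on $L_{g+1}$, in both colours at once.

Let $U$ be the set of vertices of $L_g$ whose $b$-edge is unused. Then
\[
|U|\ge q-\eta q-r-2(t-r)=q-2t+r-\eta q .
\]
If $t\le0.49q$, then $U$ spans at least $\gamma q^2$ edges by Lemma \ref{edges}. The same is true if $t>0.49q$. Indeed, in that case $r=2\lfloor q/20\rfloor$, so $|U|\ge0.09q$ and every vertex of $U$ has at least $0.07q$ neighbours in $U$.

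Call an edge $e$ spanned by $U$ \emph{eligible} if $e$ and $e+b$ are both $s$-free and both $s'$-free. By \eqref{free}, at least $(\gamma-1200\eta)q^2\ge\gamma q^2/2$ edges are eligible. None of them has type $s$ or $s'$. Say that two eligible edges \emph{clash} if the grid of one for $s$ shares an edge with the grid of the other for $s'$. Clashing edges have the same type, and an edge clashes with at most $2\cdot90^2$ others. As $q\ge p_0$, we can greedily choose more than $3q$ eligible edges no two of which clash.

Each chosen edge $e$ forms a square with $e+b$ and two unused $b$-edges, and so it defines an exchange on the Hamilton cycle of colour $b$. The $b$-edges at vertices of $U$ form a matching of size at most $q$. By Lemma \ref{many}, there are chosen edges $e,e'$ with disjoint squares whose exchanges together yield a Hamilton cycle. Use Lemma \ref{recolour} to give colour $s$ to $e$ and $e+b$, and colour $s'$ to $e'$ and $e'+b$. The four grids involved are edge-disjoint and contain no edge of colour $b$. Now switch the two squares. Colour $b$ remains a Hamilton cycle, and the required cycles are merged in both $s$ and $s'$.
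\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{sparse}}
\label{sec:pf}

In both proofs we first fix a sequence of states, then reserve patches for all its joins, and only then change the colouring.

\begin{proof}[Proof of Theorem \ref{sparse}]
Apply Lemma \ref{schedule} with $\Si=\Ga$ and $m=2000k$. It gives a sequence of joins from the initial state to the final state in which every cost is at most
\[
\frac{9}{10^4}+\frac{3}{4000}<\frac1{432}.
\]
Lemma \ref{select} with $M=1$ provides pairwise edge-disjoint patches for all the tasks. Starting from the standard colouring, carry out the joins in order by Lemma \ref{join}. Every patch is still standard when its join is reached. The last colouring realizes the final state and is therefore a Hamilton decomposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $p_0=10^{30}$. Then $|\Ga|$ is odd and every element of $S$ has order at least $p_0$. There are two cases.

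\smallskip
\textsf{Case 1.} Every heavy proper subgroup has order at least $2000k$.
\smallskip

The result follows from Theorem \ref{sparse}.

\smallskip
\textsf{Case 2.} Some heavy proper subgroup $\Si$ has order $q<2000k$.
\smallskip

Here $t=|T\cap\Si|>2k/3>q/3000$, so the assumptions made before Lemma \ref{edges} hold. Also $q>2t>k$. Let $\La$ be any heavy subgroup. Then $\La\cap\Si$ contains more than $k/3$ elements of $T$, together with their negatives. So its index in $\Si$ is less than $3000$, and hence $\Si\le\La$. Consequently, every heavy subgroup other than $\Si$ has order at least $p_0q>p_0k$.

By Lemma \ref{schedule} with $m=p_0k$, the final state can be reached by joins and one jump $(\Si,b,W)$, with every cost at most
\[
\frac{9}{p_0}+\frac{3}{2p_0}+\frac{1+\log_3q}{q}<10^{-27}.
\]
Put $M=12/\eta$, so that $M\le q$ and $10^{-27}<1/(432M)$. For each layer $L$ and each $c\in T$, divide the $c$-edges at vertices of $L$ into $\lceil q/M\rceil$ bundles of size at most $M$. Choose patches for all the joins by Lemma \ref{select}, and let $F$ be the set of their edges. A patch has at most six edges of any type. So $F$ contains at most $6\lceil q/M\rceil\le\eta q$ of the $c$-edges at vertices of $L$, for every $L$ and $c$.

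Starting from the standard colouring, carry out the joins that precede the jump by Lemma \ref{join}. Only edges of $F$ are recoloured, so we can then carry out the jump by Lemma \ref{jump}. The jump does not recolour any edge of $F$. Hence the patches of the remaining joins are still standard, and Lemma \ref{join} applies to these joins too. The resulting colouring realizes the final state, and so it is a Hamilton decomposition of $\Cay(\Ga,S)$.
\end{proof}

\end{document}
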